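\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{enumerate}
\usepackage[centering]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks[4]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{exmp}{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\hdim}{\dim_H}
\DeclareMathOperator{\pdim}{\dim_P}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fw}{\mathfrak w}
\newcommand{\ba}{\mathbf a}
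\newcommand{\bb}{\mathbf b}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\one}{\mathbf 1}
\newcommand{\qaq}{\quad\text{and}\quad}

\begin{document}
\title[The asymptotic dimension drop]{The asymptotic dimension drop for diagonalizable flows with small holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g_t$ be a diagonalizable flow on $G/\Gamma$, where $\Gamma$ is an irreducible lattice in a semisimple Lie group $G$. Kleinbock and Mirzadeh conjectured that the Hausdorff codimension of the set of points whose orbits miss a small open set is asymptotically proportional to the measure of that set. We find the exact asymptotics of the codimension for balls with an arbitrary centre, in discrete and in continuous time. We also prove that, for all weights $(\ba,\bb)$ and $m+n\ge3$, the set of $m\times n$ matrices that are badly approximable with constant $c$ has Hausdorff dimension
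\[mn-\frac{2^{m+n-1}}{\zeta(m+n)}\cdot\frac{c}{\max_i a_i+\max_j b_j}+O(c^{6/5}).\]
This extends theorems of Hensley and Simmons to non-conformal flows. The surviving points form unions of parallelepipeds, and the main step is to show that the cover at the scale of the shortest side is asymptotically optimal.
\end{abstract}
\maketitle

\section{Introduction}
A real number $x$ is {\em badly approximable} if, for some $c>0$, the inequality $|q||qx-p|<c$ has only finitely many integer solutions with $q\ne0$. Jarn\'ik \cite{Jar} proved that these numbers form a set of full Hausdorff dimension. When $c$ is fixed the dimension is smaller than one. Its deficit was estimated by Kurzweil \cite{Kur}, and it equals $6c/\pi^2+o(c)$ by the work of Hensley \cite{Hen}. In dynamical terms, this deficit is the codimension of the set of geodesics on the modular surface that avoid a small neighbourhood of the cusp. Ferguson and Pollicott \cite{FP} obtained formulas of the same kind for small balls in conformal repellers.

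We study this question for homogeneous flows. Throughout, $G$ is a connected semisimple Lie group of dimension $D$ with finite centre and no compact factors, $\Gamma$ is an irreducible lattice in $G$, and $X=G/\Gamma$. An inner product on the Lie algebra $\fg$ gives a right-invariant Riemannian metric on $G$, and hence a metric on $X$. Let $\mu$ be the normalized volume on $X$. Let $g_t=\exp(t\xi)$, where $\xi\ne0$ and $\ad\xi$ is diagonalizable over $\R$. Write $g=g_1$, and let $\lambda>0$ be the largest eigenvalue of $\ad\xi$. For $T\in\{\Z,\R\}$ and a {\em hole} $U\subset X$, define
\[E_T(U)=\{x\in X:g_tx\notin U\text{ for all sufficiently large }t\in T\}.\]
This is a countable union of diffeomorphic images of the set of points whose whole forward orbit misses $U$, so the two sets have the same dimension.

For compact $X$, Kadyrov \cite{Kad} showed that a ball of radius $r$ gives a codimension at least a constant multiple of $r^D/\log(1/r)$. Kleinbock and Mirzadeh extended such bounds to other holes and to non-compact spaces \cite{KMi1,KMi2,KMi3}. Their estimates also lose a logarithmic factor. In the concluding remarks of \cite{KMi2} they conjectured that the codimension is asymptotically proportional to the measure of the hole. They pointed out that it was not clear how to remove the logarithm, or how to prove a matching bound in the other direction. Their evidence in higher rank was a theorem of Simmons \cite{Sim}, which treats neighbourhoods of the cusp in the space of lattices for flows with a single expansion rate.

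Our first result gives the asymptotics for every flow as above and every centre. Let $\omega_k$ be the volume of the unit ball of $\R^k$, and put
\[\beta_\Z(r)=\frac{\omega_Dr^D}{\vol X}\qaq\beta_\R(r)=\frac{|\xi|\,\omega_{D-1}r^{D-1}}{\vol X}.\]
To first order, these are the measure of a ball of radius $r$ and the measure flowing into it per unit time. Periodic centres require a correction. Let $\fg_\Z=\fg$ and $\fg_\R=\fg/\R\xi$, and let $\Omega\subset\fg_T$ be the image of the open unit ball of $\fg$. If $g_tz\neq z$ for all positive $t\in T$, set $\vartheta_T(z)=1$. Otherwise let $t_0\in T$ be the least period of $z$, let $\Theta$ be the map induced by $\Ad g_{t_0}$ on $\fg_T$, and set
\[\vartheta_T(z)=\frac{\vol\{Y\in\Omega:\Theta^kY\notin\Omega\text{ for all }k\ge1\}}{\vol\Omega}\in(0,1].\]
We write $\hdim$ and $\pdim$ for the Hausdorff and packing dimensions.

\begin{thm}\label{t:ball}
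For $T\in\{\Z,\R\}$ and every $z\in X$,
\[\lim_{r\to0}\frac{D-\hdim E_T(B(z,r))}{\beta_T(r)}=\frac{\vartheta_T(z)}{\lambda}.\]
The same holds with $\pdim$ in place of $\hdim$.
\end{thm}

The second result concerns the cusp. Let $d=m+n$, and let $\ba=(a_1,\dots,a_m)$ and $\bb=(b_1,\dots,b_n)$ be probability vectors with positive entries. Put
\[\|\bx\|_\ba=\max_i|x_i|^{1/a_i}\qaq\|\by\|_\bb=\max_j|y_j|^{1/b_j}.\]
Let $\Bad_{\ba,\bb}(c)$ be the set of real $m\times n$ matrices $Y$ for which
\begin{equation}\label{eq:bad}
\|Y\bq+\bp\|_\ba\,\|\bq\|_\bb<c
\end{equation}
has only finitely many solutions $(\bp,\bq)\in\Z^m\times(\Z^n\setminus\{0\})$. For equal weights, Broderick and Kleinbock \cite{BK} bounded the codimension of this set and Simmons \cite{Sim} found its first order term. For general weights, the best bound we know of is that of Kleinbock and Mirzadeh \cite{KMi1}, who showed that the codimension is at least a constant multiple of $c/\log(1/c)$.

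\begin{thm}\label{t:bad}
Let $d=m+n\ge3$. For all weights $\ba,\bb$, as $c\to0$,
\[\hdim\Bad_{\ba,\bb}(c)=mn-\frac{2^{d-1}}{\zeta(d)}\cdot\frac{c}{\max_ia_i+\max_jb_j}+O(c^{6/5}).\]
The same holds with $\pdim$ in place of $\hdim$.
\end{thm}

Here the relevant space is $X=\SL_d(\R)/\SL_d(\Z)$, with
\begin{equation}\label{eq:weighted}
g_t=\diag(e^{a_1t},\dots,e^{a_mt},e^{-b_1t},\dots,e^{-b_nt})\qaq u_Y=\begin{pmatrix}I_m&Y\\0&I_n\end{pmatrix},
\end{equation}
so that $\lambda=\max_ia_i+\max_jb_j$.

Both theorems come from one estimate for general holes. Let $H$ be either the expanding horospherical subgroup of $g$ or, in the setting \eqref{eq:weighted}, the group of all $u_Y$. Denote its Lie algebra by $\fh$. For $A\subset X$, $x\in X$ and $\delta>0$, write
\begin{gather*}
E(A,x)=\{h\in H:hx\in E_\Z(A)\},\\
A^{+\delta}=\bigcup_{y\in A}B(y,\delta),\qquad A^{-\delta}=\{y\in X:B(y,\delta)\subset A\}.
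\end{gather*}

\begin{thm}\label{t:m}
For every $\alpha\ge1$ there are $C,p_0>0$ with the following property. Let $0<p<p_0$, $\delta=p^\alpha$ and $J=\lceil\log^2(1/p)\rceil$. Let $A\subset X$ be a Borel set with $\mu(A^{+\delta})\le p$, and put
\[\gamma=\mu(A^{-\delta})-\sum_{j=1}^J\mu(A\cap g^{-j}A)-p^{6/5}.\]
Then, for every $x\in X$,
\[\dim\fh-\frac{p+Cp^{6/5}}{\lambda}\le\hdim E(A,x)\le\pdim E(A,x)\le\dim\fh-\frac\gamma\lambda.\]
The same inequalities hold with $E_\Z(A)$ and $D$ in place of $E(A,x)$ and $\dim\fh$.
\end{thm}

\begin{rem}
The points of $H$ that survive until time $N$ fill a proportion of about $e^{-pN}$ of a ball. Roughly speaking, they form a union of parallelepipeds with sides $e^{-\chi N}$, where $\chi$ runs over the eigenvalues of $\ad\xi$ on $\fh$. A similar geometry appears in He's treatment \cite{He} of shrinking parallelepiped targets. There each side length gives a candidate cover by balls, and the best one is shown to be optimal by estimating a mass distribution at all scales between the side lengths. In our problem the shortest side gives codimension at least about $p/\lambda$. Volume estimates alone bound the codimension from above only by about $p/\lambda'$, where $\lambda'$ is the smallest eigenvalue on $\fh$. To close this gap, we show that the hole removes nearly the same proportion from most lines in the fastest direction (Lemma \ref{l:fibre}). This yields a measure that loses almost nothing at the intermediate scales (Lemma \ref{l:density}).
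\end{rem}

\begin{rem}
The conjecture has to be read for natural families of holes, because $U$ and $U\cup g^{-1}U\cup\dots\cup g^{-k}U$ have the same surviving points. For balls, Theorem \ref{t:ball} confirms it as stated in discrete time. In continuous time it holds once the ball is replaced by the set that the ball sweeps out in unit time. The number $\vartheta_T(z)$ is an extremal index, as in \cite{FP,FFT,KL}, and we borrow from \cite{FFT} the device of counting only the last visit in a cluster.
\end{rem}

The next two examples show the effect of a periodic centre and of unequal weights.

\begin{exmp}
Let $G=\SL_2(\R)$ and $\xi=\diag(1/2,-1/2)$, and choose an inner product for which the eigenspaces of $\ad\xi$ are orthogonal. Suppose that $z$ has least period $t_0$ under the flow. Then $\lambda=1$, $\Omega$ is a disc and $\Theta=\diag(e^{t_0},e^{-t_0})$. Since $k\mapsto|\Theta^kY|^2$ is convex, we have $\vartheta_\R(z)=1-\vol(\Omega\cap\Theta^{-1}\Omega)/\vol\Omega$. Hence
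\[\hdim E_\R(B(z,r))=3-\Big(1-\frac4\pi\arctan e^{-t_0}+o(1)\Big)\frac{\pi|\xi|r^2}{\vol X}.\]
\end{exmp}

\begin{exmp}
Let $m=2$, $n=1$ and $a_1\ge a_2$. Then
\[\hdim\Bad_{\ba,\bb}(c)=2-\frac{4c}{\zeta(3)(1+a_1)}+O(c^{6/5}).\]
To first order the measure of the hole does not depend on the weights, but the codimension does. Its leading coefficient is largest for equal weights.
\end{exmp}

Section \ref{s:flows} collects the facts about mixing that we use. Section \ref{s:products} introduces a random product in $H$ and estimates its visits to a hole. Theorem \ref{t:m} is proved in Section \ref{s:proof}, and Theorems \ref{t:ball} and \ref{t:bad} in Section \ref{s:app}.

\section{Diagonalizable flows}\label{s:flows}
We write $a\lesssim b$ if $a\le Cb$ for a constant $C$. The letter $C$ denotes a large constant that may change from line to line.

Give $H$ the induced right-invariant Riemannian metric, and let $|h|$ be the distance from $h$ to the identity. Then $|hh'|\le|h|+|h'|$ and $\dist(hx,x)\le|h|$. For both choices of $H$, the largest eigenvalue of $\ad\xi$ on $\fh$ is $\lambda$. Let $\lambda'>0$ be the smallest one. For $t\ge0$,
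\begin{equation}\label{eq:conj}
|g_{-t}hg_t|\lesssim e^{-\lambda't}|h|\qaq|g_thg_{-t}|\lesssim e^{\lambda t}|h|.
\end{equation}
The map $\exp\colon\fh\to H$ is a diffeomorphism, and it carries Lebesgue measure to a bi-invariant Haar measure $dh$. Write $\fh=\fv\oplus\fw$, where $\fv$ is the $\lambda$-eigenspace and $\fw$ is the sum of the other eigenspaces, possibly zero. Since $\lambda$ is maximal, $\fv$ is central in $\fh$. For $v\in\fv$ we have $\Ad(\exp v)\xi=\xi-\lambda v$, and $\ad v$ is nilpotent. Thus
\begin{equation}\label{eq:Adv}
|v|\lesssim\|\Ad\exp v\|\lesssim(1+|v|)^C.
\end{equation}

Let $C_b^\infty(X)$ be the space of smooth functions all of whose derivatives along $\fg$ are bounded. Fix a large integer $\ell$, and let $S(\psi)$ be the largest supremum norm of the derivatives of $\psi$ of order at most $\ell$, taken along a fixed basis of $\fg$. For $\sigma\in G$,
\[S(\psi_1\psi_2)\lesssim S(\psi_1)S(\psi_2)\qaq S(\psi\circ\sigma)\lesssim\|\Ad\sigma\|^\ell S(\psi).\]
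Given $A\subset X$ and $0<r\le1$, convolving $\one_{A^{+r/2}}$ with a bump function on $G$ produces $\psi\in C_b^\infty(X)$ with
\begin{equation}\label{eq:smooth}
\one_A\le\psi\le\one_{A^{+r}}\qaq S(\psi)\lesssim r^{-\ell}.
\end{equation}

We rely on two known results. The first is exponential mixing, which follows from the strong spectral gap for irreducible lattices.

\begin{lem}[{\cite[\S3]{KM99}, \cite{KS}}]\label{l:mix}
There is $\kappa>0$ such that for all $\sigma\in G$ and $\psi_1,\psi_2\in C_b^\infty(X)$,
\[\Big|\int\psi_1(\sigma x)\psi_2(x)\,d\mu(x)-\mu(\psi_1)\mu(\psi_2)\Big|\lesssim S(\psi_1)S(\psi_2)\|\Ad\sigma\|^{-\kappa}.\]
\end{lem}

The second is the effective equidistribution of expanding translates of $H$. It is due to Kleinbock and Margulis \cite{KM96,KM12}. The form below is property (EEP) of \cite{KMi1}, where it is established for both of our choices of $H$. Fix a point $o\in X$.

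\begin{lem}[{\cite[\S2]{KMi1}}]\label{l:eep}
There are $\kappa>0$ and $C_0\ge1$ such that the following holds with $\tau(x):=C_0(1+\dist(x,o))$. If $f\in C^\infty(H)$ is supported in the unit ball, $\psi\in C_b^\infty(X)$, $x\in X$ and $t\ge\tau(x)$, then
\[\Big|\int_Hf(h)\psi(g_thx)\,dh-\mu(\psi)\int_Hf(h)\,dh\Big|\lesssim\|f\|_{C^\ell}S(\psi)e^{-\kappa t}.\]
\end{lem}

In \cite{KMi1} the condition on $t$ is that it exceed a constant plus a multiple of $\log(1/r_0(x))$, where $r_0(x)$ is the injectivity radius at $x$. This follows from $t\ge\tau(x)$, because $r_0(x)\gtrsim e^{-C\dist(x,o)}$.

There is a constant $C_1$ such that
\begin{equation}\label{eq:speed}
\tau(g_thx)\le\tau(x)+C_1(1+t)\qquad(t\ge0,\ |h|\le1).
\end{equation}
This is enough to control the cusp.

\begin{lem}\label{l:cusp}
After decreasing $\kappa$, we have $\mu\{\tau>R\}\lesssim e^{-\kappa R}$ for $R\ge0$. If $f$ is a smooth probability density supported in the unit ball of $H$ and $t\ge\tau(x)$, then
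\[\int_Hf(h)\one_{\{\tau>R\}}(g_thx)\,dh\lesssim e^{-\kappa R}+\|f\|_{C^\ell}e^{-\kappa t}.\]
\end{lem}
\begin{proof}
By \eqref{eq:smooth}, there is $\psi_R$ with $\one_{\{\tau>R\}}\le\psi_R\le\one_{\{\tau>R-C_0\}}$ and $S(\psi_R)\lesssim1$. Let $R$ be large and $t=R/(2C_1)$. By \eqref{eq:speed}, $\psi_R(g_tho)=0$ whenever $|h|\le1$. Lemma \ref{l:eep}, with $x=o$ and a fixed density, gives $\mu(\psi_R)\lesssim e^{-\kappa R/(2C_1)}$. This proves the first assertion. The second follows by applying Lemma \ref{l:eep} to $\psi_R$ again.
\end{proof}

\section{Random products of parallelepipeds}\label{s:products}
The codimension we are after is so small that we cannot afford a constant factor at each step of a Cantor construction. We therefore work with a random product in $H$, and not with tilings by parallelepipeds. Convolutions are used in a similar way in \cite{KKLM}.

Fix $\alpha\ge1$, let $p$ be small, and let $\delta$ and $J$ be as in Theorem \ref{t:m}. Put
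\[J_0=\lceil\log^{3/2}(1/p)\rceil,\qquad M=\lceil\log^3(1/p)\rceil,\qquad L=\lceil p^{-3/4}\rceil,\qquad\eta=p^{9/20}.\]
In this section and the next, constants may depend on $\alpha$. They do not depend on $p$, on the hole or on the base point unless we say so. A quantity is {\em negligible} if it is $O(p^N)$ for every $N$, with the same uniformity. For fixed $c,C>0$, both $\delta^{-C}e^{-cJ_0}$ and $\delta^{-C}e^{CJ-cM}$ are negligible.

Fix smooth probability densities on $\fv$ and $\fw$ that are supported in the unit balls and positive at the origin. Let $\nu_\fv$ and $\nu_\fw$ be the corresponding measures scaled down by the factor $\varepsilon_0\delta$, where $\varepsilon_0$ is a small constant. Let $\nu$ be the image of $\nu_\fv\times\nu_\fw$ under
\[(v,w)\mapsto\exp(v+w)=\exp(v)\exp(w).\]
Suppose that $h$ has law $\nu$ and that $\tilde h\in H$ is fixed, with $|\tilde h|\le\delta$. Then the law of $\tilde hh$ has a density supported in the unit ball, with $C^\ell$ norm $O(\delta^{-C})$. Its total variation distance from $\nu$ is $O(\delta^{-C}|\tilde h|)$.

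Let $\varphi(h)=g^{-L}hg^L$. Given $x_0\in X$ and $h_1,h_2,\dots$ in the support of $\nu$, define
\[h^{(k)}=\varphi^{k-1}(h_k)\cdots\varphi(h_2)h_1\qaq x_k=g^Lh_kx_{k-1}=g^{kL}h^{(k)}x_0.\]
We call the points $g^th_kx_{k-1}$, $0\le t<L$, the {\em $k$th block}. Here and below, exponents of $g$ are integers.

\begin{lem}\label{l:shadow}
If $\varepsilon_0$ is small enough, then $h^{(k)}$ converges to some $h^{(\infty)}\in H$. For $1\le k\le\infty$ we have $h^{(k)}=\tilde hh_1$, where $\tilde h$ depends only on $h_2,h_3,\dots$ and $|\tilde h|\lesssim\delta e^{-\lambda'L}$. Moreover,
\[\dist\big(g^{kL+t}h^{(\infty)}x_0,\ g^th_{k+1}x_k\big)<\delta/4\qquad(k\ge0,\ 0\le t<L).\]
\end{lem}
\begin{proof}
The first two assertions follow from \eqref{eq:conj}. The point $g^{kL+t}h^{(\infty)}x_0$ is obtained from $g^th_{k+1}x_k$ by applying successively the elements $g^{t-jL}h_{k+1+j}g^{jL-t}$, $j\ge1$. By \eqref{eq:conj}, their sizes add up to $O(\varepsilon_0\delta)$.
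\end{proof}

In the next two lemmas, $\psi\in C_b^\infty(X)$ satisfies $0\le\psi\le1$ and $S(\psi)\lesssim\delta^{-\ell}$, while $x\in X$ and $t\ge\max\{M,\tau(x)\}$.

\begin{lem}\label{l:two}
The following identities hold up to negligible errors.
\begin{enumerate}[(1)]
\item If $|\tilde h|\le\delta$, then $\int\psi(g^t\tilde hhx)\,d\nu(h)=\mu(\psi)$.
\item If $1\le j\le J$, then $\int\psi(g^thx)\psi(g^{t+j}hx)\,d\nu(h)=\mu(\psi\cdot\psi\circ g^j)$.
\item If $j>J$ and $\psi$ vanishes outside $\{\tau\le2J_0\}$, then the integral in (2) equals $\mu(\psi)^2$.
\end{enumerate}
\end{lem}
\begin{proof}
Items (1) and (2) follow from Lemma \ref{l:eep}, since $S(\psi\cdot\psi\circ g^j)\lesssim\delta^{-2\ell}e^{CJ}$ for $j\le J$.

For (3), put $s=t+J_0$. For $h'$ in the support of $\nu$, replacing $h$ by $(g^{-s}h'g^s)h$ changes the integral negligibly. After averaging over $h'$, we are left with
\[\iint\psi\big((g^{-J_0}h'g^{J_0})g^thx\big)\,\psi\big(g^{j-J_0}h'g^shx\big)\,d\nu(h')\,d\nu(h).\]
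The first factor differs from $\psi(g^thx)$ by $O(\delta^{-\ell}e^{-\lambda'J_0})$, so we may replace it by $\psi(g^thx)$. If this value is not zero, then \eqref{eq:speed} gives $\tau(g^shx)\lesssim J_0$, and hence $\tau(g^shx)\le j-J_0$. By Lemma \ref{l:eep} at the base point $g^shx$, the integral of the second factor over $h'$ is $\mu(\psi)$ up to a negligible error. Now apply (1).
\end{proof}

A single orbit of $\exp\fv$ need not equidistribute. For our purposes it is enough that most of them do.

\begin{lem}\label{l:fibre}
The quantity
\[\int\Big|\int\psi\big(g^t\exp(v+w)x\big)\,d\nu_\fv(v)-\mu(\psi)\Big|\,d\nu_\fw(w)\]
is negligible.
\end{lem}
\begin{proof}
Put $\Psi(y)=\int\psi(\exp(e^{\lambda J}v')y)\,d\nu_\fv(v')$. Then
\[\Psi\big(g^t\exp(v+w)x\big)=\int\psi\big(g^t\exp(v+e^{-\lambda(t-J)}v'+w)x\big)\,d\nu_\fv(v').\]
Translation by $e^{-\lambda(t-J)}v'$ changes $\nu_\fv$ negligibly in total variation. So we may replace $\psi$ by $\Psi$ in the inner integral of the statement. By the Cauchy--Schwarz inequality, it remains to show that
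\[\int\big(\Psi(g^thx)-\mu(\psi)\big)^2\,d\nu(h)\]
is negligible. By \eqref{eq:Adv}, $S(\Psi)\lesssim\delta^{-\ell}e^{CJ}$. Hence, by Lemma \ref{l:eep}, this integral differs negligibly from
\[\int(\Psi-\mu(\psi))^2\,d\mu=\iint\Big(\int\psi\big(\exp(e^{\lambda J}(v-v'))y\big)\psi(y)\,d\mu(y)-\mu(\psi)^2\Big)\,d\nu_\fv(v)\,d\nu_\fv(v').\]
The pairs with $|v-v'|\le e^{-\lambda J/2}$ have measure $O(\delta^{-1}e^{-\lambda J/2})$. For all other pairs, Lemma \ref{l:mix} and \eqref{eq:Adv} bound the integrand by $O(\delta^{-2\ell}e^{-\kappa\lambda J/2})$. Both contributions are negligible.
\end{proof}

\section{Proof of Theorem \ref{t:m}}\label{s:proof}
\subsection{Upper bound of $\pdim E(A,x)$}
We may assume that $\gamma>0$. Note that $\gamma\le p$. In this subsection $h_1,h_2,\dots$ are independent with law $\nu$. A block is a {\em hit} if one of its points lies in $A^{-\delta/2}$.

\begin{lem}\label{l:hit}
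If $\tau(x_0)\le M$, then the first block is a hit with probability at least $\gamma L+p^{1/2}$.
\end{lem}
\begin{proof}
Apply \eqref{eq:smooth} to $A^{-\delta}\cap\{\tau\le J_0\}$ with $r=\delta/2$. The resulting function $\psi$ vanishes outside $A^{-\delta/2}\cap\{\tau\le2J_0\}$. We have $\mu(\psi)\le p$, and by Lemma \ref{l:cusp}, $\mu(\psi)\ge\mu(A^{-\delta})$ up to a negligible error.

Write $\psi_t=\psi(g^th_1x_0)$. The indicator of a hit is at least
\[1-\prod_{M\le t<L}(1-\psi_t)\ge\sum_{M\le t<L}\psi_t-\sum_{M\le t<t'<L}\psi_t\psi_{t'}.\]
By Lemma \ref{l:two}, up to a negligible error, its expectation is at least
\[(L-M)\mu(A^{-\delta})-L\sum_{j=1}^J\mu(A\cap g^{-j}A)-L^2p^2\ge\gamma L+Lp^{6/5}-Mp-L^2p^2.\]
Since $Lp^{6/5}\ge p^{9/20}$ and $Mp+L^2p^2\lesssim p^{1/2}$, the lemma follows for small $p$.
\end{proof}

Far out in the cusp we cannot guarantee a hit, so we wait until Lemma \ref{l:eep} applies. Put $k(x)=\lceil\tau(x)/L\rceil$ and
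\[W(x)=\begin{cases}1&\text{if }\tau(x)\le M,\\2e^{\gamma Lk(x)}&\text{if }\tau(x)>M.\end{cases}\]
Let $P_k(x)$ be the probability that none of the first $k$ blocks is a hit when $x_0=x$.

\begin{lem}\label{l:survive}
For all $k\ge0$ and $x\in X$, we have $P_k(x)\le W(x)e^{-\gamma Lk}$.
\end{lem}
\begin{proof}
Let $x_0=x$ and $j=k(x)$, so that $jL\ge\tau(x)$. By \eqref{eq:speed}, $\tau(x_j)\le C_2jL$ for a constant $C_2$. Also $W\le3e^{\gamma\tau}$, because $\gamma L$ is small. Write $x_j=g^{jL}\tilde hh_1x$ as in Lemma \ref{l:shadow}, and apply Lemma \ref{l:cusp} conditionally on $\tilde h$. Summing over integers $R$, we obtain
\begin{equation}\label{eq:W}
\EE\big[W(x_j)\one_{\{\tau(x_j)>M\}}\big]\lesssim\sum_{M\le R\le C_2jL}e^{\gamma R}\big(e^{-\kappa R}+\delta^{-C}e^{-\kappa jL}\big).
\end{equation}
As $\gamma\le p$ is small, the right hand side is negligible.

We now use induction on $k$. The case $k=0$ is trivial, so let $k\ge1$.

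\noindent\textbf{Case 1}: $\tau(x)\le M$. Then $j=1$. By the Markov property, the induction hypothesis, Lemma \ref{l:hit} and \eqref{eq:W},
\[P_k(x)\le e^{-\gamma L(k-1)}\,\EE\big[\one_{\{\text{first block is not a hit}\}}W(x_1)\big]\le e^{-\gamma L(k-1)}(1-\gamma L)\le e^{-\gamma Lk}.\]

\noindent\textbf{Case 2}: $\tau(x)>M$. If $k\le j$, then $W(x)e^{-\gamma Lk}\ge1$ and there is nothing to prove. If $k>j$, then \eqref{eq:W} gives $\EE W(x_j)\le2$, and so
\[P_k(x)\le\EE P_{k-j}(x_j)\le2e^{-\gamma L(k-j)}=W(x)e^{-\gamma Lk}.\qedhere\]
\end{proof}

We now cover the surviving points at the scale of the shortest side. Fix $x\in X$. In this paragraph constants may depend on $p$ and $x$. Let
\[Z(x)=\{h\in H:g^thx\notin A\text{ for all }t\ge0\}.\]
By \eqref{eq:conj}, there is $c>0$ such that every $h$ within distance $r_k:=ce^{-\lambda kL}$ of $Z(x)$ satisfies
\begin{equation}\label{eq:miss}
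g^thx\notin A^{-\delta/4}\qquad(0\le t<kL).
\end{equation}
Take $x_0=x$. If $h^{(\infty)}$ satisfies \eqref{eq:miss}, then by Lemma \ref{l:shadow} none of the first $k$ blocks is a hit. The same lemma shows that the density of $h^{(\infty)}$ is bounded below on some ball $2B$ centred at the identity. By Lemma \ref{l:survive}, for large $k$ the $r_k$-neighbourhood of $Z(x)\cap B$ therefore has Haar measure
\[\lesssim e^{-\gamma Lk}\lesssim r_k^{\gamma/\lambda}.\]
So $Z(x)\cap B$ can be covered by $\lesssim r_k^{\gamma/\lambda-\dim\fh}$ balls of radius $r_k$, and its upper box dimension is at most $\dim\fh-\gamma/\lambda$.

This holds for every $x$. Since $Z(hx)=Z(x)h^{-1}$ and $E(A,x)=\bigcup_{t\ge0}g^{-t}Z(g^tx)g^t$, countable stability gives
\[\pdim E(A,x)\le\dim\fh-\gamma/\lambda.\]

\subsection{Lower bound of $\hdim E(A,x)$}
By \eqref{eq:smooth}, choose $\psi$ with $\one_{A^{+\delta/2}}\le\psi\le\one_{A^{+\delta}}$. Then $\mu(\psi)\le p$. Lemma \ref{l:fibre} says nothing about the first $M$ points of a block, so we arrange to start each block at a point where these cause little harm. Put
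\[b(x)=\nu\{h:g^thx\in A^{+\delta/2}\text{ for some }0\le t<M\},\]
and call $x$ {\em safe} if $\tau(x)\le M$ and $b(x)\le\eta$.

\begin{lem}\label{l:safe}
If $x\in X$ and $s\ge\max\{L,\tau(x)\}$, then $\nu\{h:g^shx\text{ is not safe}\}\le2\eta$.
\end{lem}
\begin{proof}
By Lemma \ref{l:cusp}, the set of $h$ with $\tau(g^shx)>M$ has negligible measure. By Lemma \ref{l:two}(1),
\[\int b(g^shx)\,d\nu(h)\le\sum_{0\le t<M}\iint\psi\big(g^{s+t}(g^{-s}h'g^s)hx\big)\,d\nu(h)\,d\nu(h')\le2Mp\le\eta^2.\]
Markov's inequality finishes the proof.
\end{proof}

For a safe point $x$, let $\mathcal G_x$ be the set of $(v,w)$ such that $h=\exp(v+w)$ lies in the support of $\nu$, the point $g^Lhx$ is safe, and $g^thx\notin A^{+\delta/2}$ for all $0\le t<L$. The next lemma puts a probability measure on $\mathcal G_x$ whose projection to $\fw$ has lost almost nothing.

\begin{lem}\label{l:density}
For each safe $x$ there is a probability density $F_x$ with respect to $\nu_\fv\times\nu_\fw$, jointly Borel in $(x,v,w)$ and vanishing outside $\mathcal G_x$, such that for all $v$ and $w$,
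\begin{equation}\label{eq:F}
F_x(v,w)\le e^{pL+C\eta}\qaq\int F_x(v',w)\,d\nu_\fv(v')\le e^{C\eta}.
\end{equation}
\end{lem}
\begin{proof}
Let $\pi(w)=\nu_\fv\{v:(v,w)\in\mathcal G_x\}$. Let $\epsilon(w)$ be the $\nu_\fv$-measure of those $v$ for which, with $h=\exp(v+w)$, either $g^Lhx$ is not safe or $g^thx\in A^{+\delta/2}$ for some $0\le t<M$. Since $x$ is safe, Lemma \ref{l:safe} gives $\int\epsilon\,d\nu_\fw\le3\eta$. Put
\[\Phi(w)=\sum_{M\le t<L}\int\psi\big(g^t\exp(v+w)x\big)\,d\nu_\fv(v).\]
Then $\pi\ge1-\epsilon-\Phi$ on the support of $\nu_\fw$. By Lemma \ref{l:fibre}, $\int(\Phi-pL)^+\,d\nu_\fw$ is negligible.

Set $\pi_0=1-pL\ge1/2$. Then $\min\{1,\pi/\pi_0\}\ge1-2\epsilon-2(\Phi-pL)^+$ on the support of $\nu_\fw$, and hence
\[I:=\int\min\{1,\pi/\pi_0\}\,d\nu_\fw\ge1-7\eta.\]
Define
\[F_x(v,w)=\frac{\one_{\mathcal G_x}(v,w)}{I\max\{\pi(w),\pi_0\}}.\]
Its integral over $v$ is $I^{-1}\min\{1,\pi(w)/\pi_0\}$. This shows that $F_x$ is a probability density and proves the second inequality in \eqref{eq:F}. The first holds because $F_x\le(I\pi_0)^{-1}$ and $(pL)^2\le\eta$.
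\end{proof}

Fix $x\in X$. By Lemma \ref{l:safe}, there is a safe point of the form $x_0=g^shx$. The map $h'\mapsto g^{-s}h'g^sh$ is a diffeomorphism of $H$ that takes $E(A,x_0)$ onto $E(A,x)$. It therefore suffices to consider $x_0$.

Choose $h_k=\exp(v_k+w_k)$ successively, giving $(v_k,w_k)$ the conditional law $F_{x_{k-1}}\,d\nu_\fv\,d\nu_\fw$. Almost surely every $x_k$ is safe and no block meets $A^{+\delta/2}$. By Lemma \ref{l:shadow}, the law of $h^{(\infty)}$ is then carried by $E(A,x_0)$.

We estimate the probability that $h^{(\infty)}$ lies in a ball $B(h_0,r)\subset H$ with $0<r<1$. Put
\[k_1=\Big\lceil\frac{\log(1/r)}{\lambda L}\Big\rceil\qaq k_2=\Big\lceil\frac{\log(1/r)}{\lambda'L}\Big\rceil\ge k_1.\]
The factors of $h^{(\infty)}$ fall into three ranges. Those with $k>k_2$ move it by $O(r)$ in total, by \eqref{eq:conj}. For $k_1<k\le k_2$, we have
\[\varphi^{k-1}(h_k)=\exp\big(e^{-\lambda(k-1)L}v_k\big)\,\varphi^{k-1}(\exp w_k).\]
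The first terms on the right are central in $H$, and their product has size $O(r)$. The factors with $k\le k_1$ are kept as they are. Thus $h^{(\infty)}$ is within distance $O(r)$ of
\[h^*:=\varphi^{k_2-1}(\exp w_{k_2})\cdots\varphi^{k_1}(\exp w_{k_1+1})\,h^{(k_1)},\]
and consequently
\[\PP\big(h^{(\infty)}\in B(h_0,r)\big)\le\int\one_{B(h_0,Cr)}(h^*)\prod_{k=1}^{k_2}F_{x_{k-1}}(v_k,w_k)\,d\nu_\fv(v_k)\,d\nu_\fw(w_k).\]

The element $h^*$ does not depend on $v_k$ for $k>k_1$. Hold all the $w_k$ fixed, and integrate in $v_{k_2},v_{k_2-1},\dots,v_{k_1+1}$, in this order. At each step the variable occurs in only one of the remaining factors, so the second inequality in \eqref{eq:F} bounds its integral by $e^{C\eta}$. For $k\le k_1$ we use the first inequality in \eqref{eq:F}.

What is left is the probability that $h^*\in B(h_0,Cr)$ when all the variables are independent with laws $\nu_\fv$ and $\nu_\fw$. In that case $h^*$ is a left translate of $h_1$ by an independent element, so this probability is $\lesssim\delta^{-C}r^{\dim\fh}$. Since $\eta/L\le p^{6/5}$, we conclude that
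\[\PP\big(h^{(\infty)}\in B(h_0,r)\big)\lesssim\delta^{-C}r^{\dim\fh}\,e^{pLk_1+C\eta k_2}\lesssim\delta^{-C}r^{\dim\fh-(p+Cp^{6/5})/\lambda}.\]
The mass distribution principle \cite[Chapter 4]{Fal} gives
\[\hdim E(A,x)\ge\dim\fh-\frac{p+Cp^{6/5}}{\lambda}.\]

\subsection{Dimension of $E_\Z(A)$}
Take $H$ to be the expanding horospherical subgroup. Let $Q$ be the connected subgroup whose Lie algebra is the sum of the eigenspaces of $\ad\xi$ with non-positive eigenvalues. Choose a ball $O\subset Q$ around the identity so small that $g^t\sigma g^{-t}$ stays within distance $\delta/2$ of the identity for all $\sigma\in O$ and $t\ge0$.

For each $x$, the map $(\sigma,h)\mapsto\sigma hx$ is a local diffeomorphism from $O\times H$ to $X$, and the images of countably many of these maps cover $X$. The preimage of $E_\Z(A)$ lies between
\[O\times E(A^{+\delta/2},x)\qaq O\times E(A^{-\delta/2},x).\]
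Apply the bounds already proved to $A^{+\delta/2}$ and $A^{-\delta/2}$, with the same $p$ and with $\alpha+1$ in place of $\alpha$. As $p^{\alpha+1}\le\delta/2$, the hypothesis holds for both sets, and the number $\gamma$ attached to $A^{-\delta/2}$ is at least the one attached to $A$. Taking the product with $O$ adds $\dim O=D-\dim\fh$ to both the Hausdorff and the packing dimension. This completes the proof of Theorem \ref{t:m}.\qed

\section{Proofs of Theorems \ref{t:ball} and \ref{t:bad}}\label{s:app}
\subsection{Small balls}
Fix $T$ and $z$, and write $\beta=\beta_T$ and $\vartheta=\vartheta_T(z)$. Constants may now depend on $z$. For an integer $K\ge1$, put
\[N_K(r)=\bigcup_{t\in T\cap[0,K)}g_{-t}B(z,r)=\bigcup_{0\le j<K}g^{-j}N_1(r).\]
Then $E_T(B(z,r))=E_\Z(N_1(r))$.

\begin{lem}\label{l:tube}
For each $K$, the ratio $\mu(N_K(r))/\beta(r)$ has a limit $V_K$ as $r\to0$. Moreover, $0\le V_{K+1}-V_K\le1$ and $V_{K+1}-V_K\to\vartheta>0$ as $K\to\infty$.
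\end{lem}
\begin{proof}
First let $T=\R$. Identify $\fg_\R$ with $\xi^\perp$, so that $\Omega$ is the unit ball of $\xi^\perp$. Near $\R\times\{0\}$, the map $(s,Y)\mapsto g_{-s}\exp(Y)z$ is a local diffeomorphism from $\R\times\xi^\perp$ to $X$. It pulls $\mu$ back to
\[(1+O(|Y|))\,\frac{|\xi|\,ds\,dY}{\vol X}.\]
The set $N_K(r)$ lies between the images of
\[[0,K)\times(r-Cr^2)\Omega\qaq[-Cr,K+Cr]\times(r+Cr^2)\Omega.\]
If $z$ is not periodic, the map is injective on these sets for small $r$, and so $V_K=K$.

Suppose that $z$ has least period $t_0$. For bounded $k$ and $|Y|\lesssim r$,
\[g_{-kt_0}\exp(Y)z=\exp\big((\Ad g_{-kt_0})Y\big)z=g_{s'}\exp\big(\Theta^{-k}Y+O(r^2)\big)z,\qquad s'=O(r).\]
Hence, up to measure $o(r^{D-1})$, the set $N_K(r)$ is the injective image of
\[\Big\{(s,Y):0\le s<t_0,\ Y\in r\bigcup_{k\ge0,\ s+kt_0<K}\Theta^{-k}\Omega\Big\}.\]
Put $\vartheta_k=\vol\big(\Omega\setminus\bigcup_{1\le i\le k}\Theta^{-i}\Omega\big)/\vol\Omega$, with $\vartheta_0=1$. Since $\Theta$ preserves volume,
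\[\vol\bigcup_{0\le i\le k}\Theta^{-i}\Omega=(\vartheta_0+\dots+\vartheta_k)\vol\Omega.\]
It follows that $V_K=\int_0^K\vartheta_{\lfloor s/t_0\rfloor}\,ds$.

For $T=\Z$ the same computation applies with $Y\in\fg$ and $s\in\Z$. It gives $V_K=K$ in the non-periodic case and $V_K=\sum_{0\le s<K}\vartheta_{\lfloor s/t_0\rfloor}$ in the periodic case.

As $\vartheta_k$ decreases to $\vartheta$, it remains to see that $\vartheta>0$ when $z$ is periodic. For almost every $Y\in\Omega$ we have $\Theta^kY\to\infty$, so the $\Theta$-orbit of $Y$ has a last point in $\Omega$. Thus countably many preimages of the set defining $\vartheta$ cover almost all of $\Omega$, and this set has positive volume.
\end{proof}

\begin{lem}\label{l:short}
For small $r$ and all $j\ge1$,
\[\mu\big(N_1(r)\cap g^{-j}N_1(r)\big)\lesssim(e^{-\lambda j}+r)\beta(r).\]
\end{lem}
\begin{proof}
Write $N=N_1(r)$. Fix a unit vector $v\in\fv$ and let $u_s=\exp(sv)$. The set $N$ lies within distance $O(r)$ of $\{g_{-t}z:t\in T\cap[0,1]\}$, which is either a finite set or a compact piece of an orbit of the flow. The vectors $v$ and $\xi$ are linearly independent, so every $u_s$-orbit segment of unit length spends time $O(r)$ in $N$. Therefore, for all $y\in X$,
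\[\frac1r\int_0^r\one_N(u_{e^{\lambda j}s}\,y)\,ds\lesssim\frac{r(1+re^{\lambda j})}{re^{\lambda j}}=e^{-\lambda j}+r.\]
Since $\mu$ is invariant under $u_s$,
\[\mu(N\cap g^{-j}N)=\int\frac1r\int_0^r\one_N(u_sx)\,\one_N(u_{e^{\lambda j}s}\,g^jx)\,ds\,d\mu(x).\]
Only points $x\in N_1(Cr)$ contribute, and $\mu(N_1(Cr))\lesssim\beta(r)$ by Lemma \ref{l:tube}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ball}]
Fix $K$ and write $\Delta_K=V_{K+1}-V_K$. Let
\[A=N_1(r)\setminus g^{-1}N_K(r)\]
be the set of points of $N_1(r)$ that do not return to it within $K$ steps. We apply Theorem \ref{t:m} with $\alpha=2$ and with $p$ a constant multiple of $\beta(r)$. As $D\ge3$, we have $\delta\le r^2$ for small $r$. Also $rJ\to0$ as $r\to0$.

Put $r_\pm=r\pm C_Kr^2$, where $C_K$ is large in terms of $K$. Then
\[N_{K+1}(r_-)\setminus g^{-1}N_K(r_+)\subset A^{-\delta}\subset A^{+\delta}\subset N_{K+1}(r_+)\setminus g^{-1}N_K(r_-).\]
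Since $g^{-1}N_K(r_-)\subset N_{K+1}(r_+)$, Lemma \ref{l:tube} gives
\begin{equation}\label{eq:Apm}
\mu(A^{\pm\delta})=(\Delta_K+o(1))\beta(r)\qquad(r\to0).
\end{equation}

For the upper bound on the dimension, take $p=2\beta(r)$. We have $E_\Z(N_1(r))\subset E_\Z(A)$, and $A\cap g^{-j}A=\emptyset$ for $1\le j\le K$. Theorem \ref{t:m}, \eqref{eq:Apm} and Lemma \ref{l:short} yield
\[\lambda\big(D-\pdim E_T(B(z,r))\big)\ge\big(\Delta_K-Ce^{-\lambda K}+o(1)\big)\beta(r),\]
where $C$ does not depend on $K$.

For the lower bound, let
\[A'=A\cup\bigcup_{K<j\le2K}\big(N_1(r)\cap g^{-j}N_1(r)\big).\]
We claim that $E_\Z(A')\subset E_\Z(N_1(r))$. Suppose that the orbit of $x$ avoids $A'$ from time $t$ on and that $g^tx\in N_1(r)$. Since the orbit avoids $A$, each visit to $N_1(r)$ from time $t$ on is followed by another one within $K$ steps. So there is a visit at a time in $(t+K,t+2K]$. This means that $g^tx\in A'$, a contradiction.

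By \eqref{eq:Apm} and Lemma \ref{l:short} applied with radius $r_+$, for small $r$ the measure of $(A')^{+\delta}$ is at most
\[p:=\big(\Delta_K+Ce^{-\lambda K}+1/K\big)\beta(r).\]
Theorem \ref{t:m} now gives
\[\lambda\big(D-\hdim E_T(B(z,r))\big)\le\big(\Delta_K+Ce^{-\lambda K}+1/K+o(1)\big)\beta(r).\]
Divide both estimates by $\beta(r)$, let $r\to0$, and then let $K\to\infty$.
\end{proof}

\subsection{Weighted badly approximable matrices}
Let $X$ be the space of unimodular lattices in $\R^d$, with $d\ge3$, and let $g_t$ and $H=\{u_Y\}$ be as in \eqref{eq:weighted}. We use the mean value formulas of Siegel \cite{Sie} and Rogers \cite{Rog}. For non-negative Borel functions $f_1,f_2$ on $\R^d$, they state that
\begin{align}
\int_X\sum_{v}f_1(v)\,d\mu&=\frac1{\zeta(d)}\int_{\R^d}f_1,\label{eq:siegel}\\
\int_X\sum_{w\ne\pm v}f_1(v)f_2(w)\,d\mu&=\frac1{\zeta(d)^2}\int_{\R^d}f_1\int_{\R^d}f_2,\label{eq:rogers}
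\end{align}
where $v$ and $w$ run over the primitive vectors of the lattice.

For a bounded symmetric Borel set $R\subset\R^d$, let $A(R)$ be the set of lattices with a primitive vector in $R$. Let $N$ be the number of pairs $\pm v$ of such vectors, and put $V=\vol(R)/(2\zeta(d))$. The mean of $N$ is $V$, and the mean of $N(N-1)$ is $V^2$. Hence
\begin{equation}\label{eq:AR}
V-V^2/2\le\mu(A(R))\le V.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:bad}]
Define
\[R(c,s_1,s_2)=\{(\bx,\by)\in\R^m\times\R^n:\|\bx\|_\ba\|\by\|_\bb<c,\ s_1\le\|\by\|_\bb<s_2\}.\]
The sets $\{\|\bx\|_\ba<s\}$ and $\{\|\by\|_\bb<s\}$ have volumes $2^ms$ and $2^ns$. So $R(c,s_1,s_2)$ has volume $2^dc\log(s_2/s_1)$. Let $R=R(c,1,e)$ and $A=A(R)$.

The flow $g_t$ preserves $\|\bx\|_\ba\|\by\|_\bb$ and multiplies $\|\by\|_\bb$ by $e^{-t}$. Thus $g^ju_Y\Z^d\in A$ if and only if \eqref{eq:bad} has a primitive solution with $e^j\le\|\bq\|_\bb<e^{j+1}$. Every solution of \eqref{eq:bad} is a multiple of a primitive solution. A primitive solution has only finitely many multiples that are solutions, unless $Y\bq+\bp=0$. Identifying $Y$ with $u_Y$, we see that $\Bad_{\ba,\bb}(c)\subset E(A,\Z^d)$, and that the difference lies in countably many proper affine subspaces. The difference has dimension at most $mn-1$, so it suffices to prove the formula for $E(A,\Z^d)$.

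Let $\delta\le c^2$. An element of $G$ within distance $\delta$ of the identity moves the points of a fixed bounded subset of $\R^d$ by $O(c^2)$. The set $R$ is given by $1\le\|\by\|_\bb<e$ and the inequalities $|x_i|<(c/\|\by\|_\bb)^{a_i}$, whose right hand sides are at least $c/e$. Also $\|\cdot\|_\bb$ is Lipschitz on bounded sets. Hence, for a large constant $C$,
\[A(R_-)\subset A^{-\delta}\subset A^{+\delta}\subset A(R_+),\quad\text{where }R_\pm=R(c\pm Cc^2,\,1\mp Cc,\,e\pm Cc).\]
By \eqref{eq:AR}, uniformly in $\delta\le c^2$,
\[\mu(A^{\pm\delta})=\frac{2^{d-1}}{\zeta(d)}\,c+O(c^2).\]
For $j\ge1$, the symmetric sets $R$ and $g^{-j}R$ are disjoint and have the same volume. By \eqref{eq:rogers}, $\mu(A\cap g^{-j}A)\lesssim c^2$.

Apply Theorem \ref{t:m} with $\alpha=3$ and $p=2^{d-1}c/\zeta(d)+Cc^2$, where $C$ is large. For small $c$ we have $\delta=p^3\le c^2$, $\mu(A^{+\delta})\le p$ and $\gamma=2^{d-1}c/\zeta(d)+O(c^{6/5})$. Since $\dim\fh=mn$ and $\lambda=\max_ia_i+\max_jb_j$, the theorem follows.
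\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} R. Broderick and D. Kleinbock, \emph{Dimension estimates for sets of uniformly badly approximable systems of linear forms}, Int. J. Number Theory 11 (2015), 2037--2054.

\bibitem{Fal} K. Falconer, \emph{Fractal Geometry: Mathematical Foundations and Applications}, 2nd ed., Wiley, 2003.

\bibitem{FP} A. Ferguson and M. Pollicott, \emph{Escape rates for Gibbs measures}, Ergodic Theory Dynam. Systems 32 (2012), 961--988.

\bibitem{FFT} A. C. M. Freitas, J. M. Freitas and M. Todd, \emph{The extremal index, hitting time statistics and periodicity}, Adv. Math. 231 (2012), 2626--2665.

\bibitem{He} Y. He, \emph{Shrinking parallelepiped targets for $\beta$-dynamical systems}, arXiv:2311.01031.

\bibitem{Hen} D. Hensley, \emph{Continued fraction Cantor sets, Hausdorff dimension, and functional analysis}, J. Number Theory 40 (1992), 336--358.

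\bibitem{Jar} V. Jarn\'ik, \emph{Zur metrischen Theorie der diophantischen Approximationen}, Prace Mat.-Fiz. 36 (1928--29), 91--106.

\bibitem{Kad} S. Kadyrov, \emph{Exceptional sets in homogeneous spaces and Hausdorff dimension}, Dyn. Syst. 30 (2015), 149--157.

\bibitem{KKLM} S. Kadyrov, D. Kleinbock, E. Lindenstrauss and G. A. Margulis, \emph{Singular systems of linear forms and non-escape of mass in the space of lattices}, J. Anal. Math. 133 (2017), 253--277.

\bibitem{KL} G. Keller and C. Liverani, \emph{Rare events, escape rates and quasistationarity: some exact formulae}, J. Stat. Phys. 135 (2009), 519--534.

\bibitem{KS} D. Kelmer and P. Sarnak, \emph{Strong spectral gaps for compact quotients of products of $\mathrm{PSL}(2,\R)$}, J. Eur. Math. Soc. 11 (2009), 283--313.

\bibitem{KM96} D. Kleinbock and G. A. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, in Sinai's Moscow Seminar on Dynamical Systems, Amer. Math. Soc., 1996, 141--172.

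\bibitem{KM99} D. Kleinbock and G. A. Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. 138 (1999), 451--494.

\bibitem{KM12} D. Kleinbock and G. A. Margulis, \emph{On effective equidistribution of expanding translates of certain orbits in the space of lattices}, in Number Theory, Analysis and Geometry, Springer, 2012, 385--396.

\bibitem{KMi1} D. Kleinbock and S. Mirzadeh, \emph{Dimension estimates for the set of points with non-dense orbit in homogeneous spaces}, Math. Z. 295 (2020), 1355--1383.

\bibitem{KMi2} D. Kleinbock and S. Mirzadeh, \emph{On the dimension drop conjecture for diagonal flows on the space of lattices}, Adv. Math. 425 (2023), 109058; arXiv:2010.14065.

\bibitem{KMi3} D. Kleinbock and S. Mirzadeh, \emph{Dimension drop for diagonalizable flows on homogeneous spaces}, arXiv:2207.13155.

\bibitem{Kur} J. Kurzweil, \emph{A contribution to the metric theory of diophantine approximations}, Czechoslovak Math. J. 1 (1951), 149--178.

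\bibitem{Rog} C. A. Rogers, \emph{Mean values over the space of lattices}, Acta Math. 94 (1955), 249--287.

\bibitem{Sie} C. L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. 46 (1945), 340--347.

\bibitem{Sim} D. Simmons, \emph{A Hausdorff measure version of the Jarn\'ik--Schmidt theorem}, Math. Proc. Cambridge Philos. Soc. 164 (2018), 413--459.

\end{thebibliography}
\end{document}
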